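\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\rn}{\mathbb R^n}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\tf}{\mathring\nabla}
\newcommand{\con}{\mathbin{\lrcorner}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Best constants for trace-free derivatives]{Best constants in Sobolev inequalities of every order for trace-free derivatives on the entire space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the best constant in the inequality $\|\tf^{m-1}u\|_{L^{np/(n-p)}(\rn)}\le C\|\tf^m u\|_{L^p(\rn)}$, where $\tf^m u$ is the trace-free part of the $m$-th order gradient. The result holds for every order $m$ and every $p\ge1$ such that $n\ge C_0m^3p$, with $C_0$ an absolute constant. For $m=2$ it holds in every dimension, in a range of exponents that is asymptotically optimal. The best constant is explicit, and for $p>1$ we find all extremal functions. The case $p=1$ is an isoperimetric inequality of order $m$.
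\end{abstract}

\maketitle

\section{Introduction}
Let $n\ge2$, $p\in[1,n)$ and $p^*=\frac{np}{n-p}$. The smallest constant $S_{n,p}$ in the Sobolev inequality
\begin{equation}\label{i:sob}
\|u\|_{L^{p^*}(\rn)}\le S_{n,p}\|\nabla u\|_{L^p(\rn)}
\end{equation}
was found by Federer and Fleming \cite{FF} and Maz'ya \cite{Maz} for $p=1$, where \eqref{i:sob} is the isoperimetric inequality, and by Aubin \cite{Au} and Talenti \cite{Ta} for $p>1$. Their argument rests on the P\'olya--Szeg\H o principle, which turns \eqref{i:sob} into a one-dimensional inequality at no cost.

Inequalities of order $m\ge2$ can be reduced to one dimension too. Mihula \cite{Mi} did so on $\rn$ for arbitrary rearrangement-invariant norms; see \cite{CPS} for domains and \cite{BCS} for canceling operators. These reductions identify the optimal spaces but lose the constant. In \cite{Mi} one descends from order $m$ to order $m-1$ by applying a first-order inequality to each derivative separately, and the fact that they are derivatives of a single function is forgotten.

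Best constants of higher order are known mainly when the problem is scalar in disguise. For powers of the Laplacian, Talenti's comparison theorem \cite{Ta2} replaces the P\'olya--Szeg\H o principle, and Lieb \cite{Li} obtained explicit constants at particular exponents. By Plancherel's theorem this covers the full gradient when $p=2$. For tensor-valued derivatives of higher order and $p\neq2$, the published results that we know of concern the limiting case $mp=n$ (\cite{Sh,SS,RS}), where sharp pointwise representation formulas are available.

In this paper we carry out the descent from order $m$ to order $m-1$ with no loss, for trace-free derivatives. Let $\tf^mu$ denote the trace-free part of the symmetric tensor $\nabla^mu$. Thus $\tf^1u=\nabla u$ and $\tf^2u=\nabla^2u-\frac1n(\Delta u)I$. We study the inequality
\begin{equation}\label{i:main}
\|\tf^{m-1}u\|_{L^{p^*}(\rn)}\le C\|\tf^mu\|_{L^p(\rn)}.
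\end{equation}
The operator $\tf^m$ is elliptic, so for $p>1$ the two sides of \eqref{i:main} are equivalent to the usual homogeneous Sobolev norms of orders $m-1$ and $m$. For $p=1$ and $m\ge2$ the right-hand side is strictly weaker than $\|\nabla^mu\|_{L^1}$ (\cite{Or}), and \eqref{i:main} is one of Van Schaftingen's inequalities for canceling operators \cite{VS}.

Our results are stated in Section~\ref{s:main}. Theorem~\ref{t:const} asserts that the best constant in \eqref{i:main} is
\begin{equation}\label{i:K}
K_{n,m,p}=S_{n,p}\left(\frac{n+2m-4}{n+m-3}\right)^{\frac12}\left(1+\frac{(m-1)p}{n-p}\right)^{-\frac{n-1}{n}}
\end{equation}
whenever $m\ge3$ and $n\ge C_0m^3p$. For $m=2$ the same is true in every dimension, for $p$ up to approximately $(1-1/\sqrt2)n$. When $p>1$, the extremal functions are explicit, radial, and unique up to the obvious symmetries (Theorem~\ref{t:extr}). Symmetry is not automatic here: for larger $p$, radial functions do not give the best constant (Theorem~\ref{t:break}). We do not obtain the best constant for the Euclidean norm of the full tensor $\nabla^mu$ when $p\ne2$, and for $m\ge3$ we do not treat low dimensions.

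The proofs occupy Section~\ref{s:proofs}. They follow the mass transportation proof of \eqref{i:sob} by Cordero-Erausquin, Nazaret and Villani \cite{CNV}. As in Serre's work \cite{Se}, the Hessian of the transport potential is paired with a positive matrix field instead of a scalar. The difficulty is to build from $\tf^{m-1}u$ a matrix field whose divergence involves only $\tf^mu$, and not the remaining part of $\nabla^mu$. We observe that, for each direction $a$, the derivative along $a$ of a large component of $\tf^{m-1}u$ is a component of $\tf^mu$. Identities of this type were used for non-sharp estimates by Strauss \cite{St} and by Spector and Van Schaftingen \cite{SVS}. We average a suitable nonlinear function of this component over all directions and show that the result is exactly sharp on radial functions.

That a differential constraint can improve a best constant is familiar from Hardy's inequality for solenoidal and curl-free fields (\cite{CM,HT}). The last factor in \eqref{i:K} is an effect of the same kind. Some particular cases of our results are written out in Section~\ref{s:ex}.

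\section{Preliminaries}\label{s:prel}
Throughout, $n\ge2$, $p\in[1,n)$, $p'=\frac p{p-1}$, and $\omega_n$ is the volume of the unit ball. We abbreviate $\|\cdot\|_{L^p(\rn)}$ to $\|\cdot\|_p$. Following \cite{Mi}, we let $V_0^mL^p(\rn)$ consist of the $m$-times weakly differentiable real functions $u$ such that $\nabla^mu\in L^p$ and the sets $\{|\nabla^ju|>\lambda\}$ have finite measure for $0\le j<m$ and $\lambda>0$. For such $u$ we have $\nabla^{m-1}u\in L^{p^*}$ by \eqref{i:sob}.

We recall from \cite{Au,Ta} that $S_{n,1}=(n\omega_n^{1/n})^{-1}$ and, for $p>1$,
\begin{equation}\label{p:S}
S_{n,p}=\omega_n^{-\frac1n}\,n^{-\frac1p}\left(\frac{p-1}{n-p}\right)^{1-\frac1p}\left(\frac{\Gamma(n)}{\Gamma(\frac np)\Gamma(1+n-\frac np)}\right)^{\frac1n}.
\end{equation}
For $p>1$, equality in \eqref{i:sob} holds for
\begin{equation}\label{p:h}
h(y)=c\,(1+|y|^{p'})^{1-\frac np},
\end{equation}
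where we choose $c>0$ so that $\|h\|_{p^*}=1$. For $p=1$, we let $h$ be the characteristic function of the unit ball, normalized in the same way.

Tensors of order $k$ carry the Euclidean inner product of $(\rn)^{\otimes k}$. We denote by $\HH_k$ the space of symmetric trace-free tensors of order $k$, and by $A^\circ$ the orthogonal projection of a tensor $A$ onto $\HH_k$. We set $\tf^ku=(\nabla^ku)^\circ$. The map $A\mapsto\langle A,x^{\otimes k}\rangle$ identifies $\HH_k$ with the homogeneous harmonic polynomials of degree $k$; see \cite[Chapter~IV]{SW} for these. The \emph{contraction} of a symmetric tensor $A$ with a vector $a$ is defined by $\langle a\con A,B\rangle=\langle A,a\otimes B\rangle$.

For a unit vector $e$ we put
\[
P_e=I-e\otimes e,\qquad z_k=|(e^{\otimes k})^\circ|,\qquad Z_k(e)=z_k^{-1}(e^{\otimes k})^\circ .
\]
The multiples of the \emph{zonal tensor} $Z_k(e)$ are the only elements of $\HH_k$ that are invariant under the group $O_e$ of orthogonal maps fixing $e$. In particular,
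\begin{equation}\label{p:inv}
\text{every $O_e$-invariant linear functional on $Z_k(e)^\perp\subset\HH_k$ is zero.}
\end{equation}

We need the spectrum of the operator $\Lambda_eA=(e\otimes(e\con A))^\circ$ on $\HH_k$, whose quadratic form is $|e\con A|^2$. Let $n\ge3$ and $e=e_1$. On a harmonic polynomial $b$ of degree $k$,
\[
k\Lambda_eb=x_1\partial_1b-\frac{|x|^2\partial_1^2b}{n+2k-4}.
\]
Let $\Delta'$ be the spherical Laplacian in the variables $x'=(x_2,\dots,x_n)$. Since $\Delta_{x'}b=-\partial_1^2b$,
\[
-\Delta'b=(k-x_1\partial_1)(k+n-3-x_1\partial_1)b+|x'|^2\partial_1^2b=k(k+n-3)b-k(n+2k-4)\Lambda_eb.
\]
Hence the eigenvalues of $\Lambda_e$ are among the numbers
\[
\frac{k(k+n-3)-j(j+n-3)}{k(n+2k-4)},\qquad j=0,\dots,k,
\]
and the eigenspace for $j=0$ is spanned by $Z_k(e)$. The largest eigenvalue is
\[
d_k=\frac{n+k-3}{n+2k-4}.
\]
Since $A\mapsto(e\otimes A)^\circ$ is adjoint to contraction with $e$, it follows that
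\begin{equation}\label{p:z}
(e\otimes Z_{k-1}(e))^\circ=\sqrt{d_k}\,Z_k(e),\qquad z_k=\sqrt{d_k}\,z_{k-1}.
\end{equation}
By inspection, \eqref{p:z} also holds for $n=k=2$. If $n\ge2k$, the eigenvalue with $j=1$ is at most $d_k-\frac1{2k}$, so
\begin{equation}\label{p:gap}
|e\con A|^2\le\Big(d_k-\frac1{2k}\Big)|A|^2,\qquad |(e\otimes B)^\circ|^2\le\Big(d_k-\frac1{2k}\Big)|B|^2
\end{equation}
for $A\in\HH_k$ orthogonal to $Z_k(e)$ and $B\in\HH_{k-1}$ orthogonal to $Z_{k-1}(e)$. For such $B$, the tensor $(e\otimes B)^\circ$ is orthogonal to $Z_k(e)$.

For a unit vector $a$, let $\Pi_a$ be the orthogonal projection of $\HH_k$ onto $\{B\in\HH_k\colon a\con B=0\}$. This is the space of symmetric trace-free tensors on the hyperplane $a^\perp$. The nonzero eigenvalues of $\Lambda_a$ are at least $1/k$, whence
\begin{equation}\label{p:Pi}
|A-\Pi_aA|^2\le k|a\con A|^2 .
\end{equation}

With $A\in\HH_k$ we associate a matrix $\Sigma(A)$ and a quartic form $Q(A)$ by
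\[
\Sigma(A)_{ij}=\langle e_i\con A,e_j\con A\rangle,\qquad Q(A)=|\Sigma(A)|^2 .
\]
The matrix $\Sigma(A)$ is positive semidefinite with trace $|A|^2$, so $0\le Q(A)\le|A|^4$. The bilinear map defining $\Sigma$ has norm at most one. Therefore all derivatives of $Q$, viewed as multilinear maps, are bounded on the unit ball by absolute constants.

The symbol $\E$ denotes the average over unit vectors $a\in\rn$. If $|A|=1$, then $|a\con A|^2=a\cdot\Sigma(A)a$ is a convex combination of the squared coordinates of $a$ in some orthonormal basis. Thus
\begin{equation}\label{p:mom}
\big(\E|a\con A|^{2j}\big)^{1/j}\le\big(\E\,a_1^{2j}\big)^{1/j}\le\frac{2j}n,\qquad j=1,2,\dots
\end{equation}

Let $u(x)=U(|x|)$ and $\DD=\frac1r\frac{\mathrm d}{\mathrm dr}$. By induction (see \cite{LZ,MV}), $\nabla^ku$ is the sum of $\DD^kU\,x^{\otimes k}$ and of constant multiples of the symmetrized tensors $\DD^{k-j}U\,x^{\otimes(k-2j)}\otimes I^{\otimes j}$, $1\le j\le k/2$. Consequently,
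\begin{equation}\label{p:rad}
\tf^ku(x)=\DD^kU(|x|)\,(x^{\otimes k})^\circ .
\end{equation}

Finally, we use the theorem of Brenier and McCann (\cite{Br,Mc1,Mc2}). For any probability densities $f,g$ on $\rn$, there is a convex function $\phi\colon\rn\to(-\infty,\infty]$ with the following properties. The density $f$ vanishes a.e.\ outside the interior $\Omega$ of $\{\phi<\infty\}$, the map $\nabla\phi$ pushes $f\dd x$ forward to $g\dd y$, and
\begin{equation}\label{p:MA}
f=g(\nabla\phi)\det D^2\phi\quad\text{a.e.\ on $\{f>0\}$.}
\end{equation}
Here $D^2\phi$ is the pointwise Hessian in the sense of Aleksandrov.

\section{Main results}\label{s:main}
We call a triple $(n,m,p)$ \emph{admissible} if either
\begin{equation}\label{m:A}
m=2\quad\text{and}\quad 1\le p<p_n:=n\left(1-\frac{n-1}{1+\sqrt{2n(n-1)}}\right),
\end{equation}
or
\begin{equation}\label{m:B}
m\ge3,\quad p\ge1\quad\text{and}\quad n\ge C_0m^3p .
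\end{equation}
Here $C_0$ is an absolute constant, which is fixed in the proof of Proposition~\ref{q:key}. Note that $1<p_n<\frac n2+1$ and $p_n/n\to1-1/\sqrt2$. From now on we write
\[
k=m-1,\qquad\theta=\frac{p(n-1)}{n-p},\qquad\gamma=1+\frac{kp}{n-p}=1+\frac{k\theta}{n-1}.
\]
In this notation \eqref{i:K} reads $K_{n,m,p}=S_{n,p}\,d_m^{-1/2}\gamma^{-(n-1)/n}$.

\begin{theorem}\label{t:const}
Assume that $(n,m,p)$ is admissible. Then
\begin{equation}\label{m:ineq}
\|\tf^{m-1}u\|_{p^*}\le K_{n,m,p}\|\tf^mu\|_p\quad\text{for every $u\in V_0^mL^p(\rn)$.}
\end{equation}
The constant cannot be lowered, even for smooth compactly supported functions.
\end{theorem}

The next theorem describes the cases of equality.

\begin{theorem}\label{t:extr}
Assume that $(n,m,p)$ is admissible and $p>1$. A function $u\in V_0^mL^p(\rn)$ gives equality in \eqref{m:ineq} if and only if $u(x)=c\,U_0(\lambda|x-x_0|)$ for some $c\in\R$, $\lambda>0$ and $x_0\in\rn$, where
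\[
U_0(r)=\int_r^\infty(s^2-r^2)^{m-2}\,(1+s^{\gamma p'})^{1-\frac np}\,s\dd s .
\]
\end{theorem}

\begin{remark}
Theorem~\ref{t:const} is a reduction principle in which the constant is preserved. By \eqref{p:rad}, it says that \eqref{i:main} holds with a constant $C$ if and only if the Hardy-type inequality
\[
\left(\int_0^\infty\Big(\int_r^\infty f(s)\dd s\Big)^{p^*}r^{kp^*+n-1}\dd r\right)^{\frac1{p^*}}\le(n\omega_n)^{\frac1n}\sqrt{d_m}\;C\left(\int_0^\infty f(r)^p\,r^{kp+n-1}\dd r\right)^{\frac1p}
\]
holds for all $f\ge0$.
\end{remark}

In contrast with the first-order case, such an exact reduction is false for large $p$. The following theorem shows that the range \eqref{m:A} is asymptotically optimal.

\begin{theorem}\label{t:break}
Let $m=2$, $1-1/\sqrt2<\alpha<1$ and $p=\alpha n$. If $n$ is large enough, depending on $\alpha$, then \eqref{m:ineq} holds for all radial functions in $V_0^2L^p(\rn)$ but fails for some $u\in C_c^\infty(\rn)$.
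\end{theorem}

\section{Proofs of main results}\label{s:proofs}
We first solve the radial problem. The power substitution below is standard for weighted first-order inequalities (cf.~\cite{Ho}).

\begin{proposition}\label{q:rad}
Let $m\ge2$ and $p\in[1,n)$. The best constant in \eqref{i:main} among radial functions, either in $V_0^mL^p(\rn)$ or in $C_c^\infty(\rn)$, is $K_{n,m,p}$.
\end{proposition}

\begin{proof}
Let $u(x)=U(|x|)$, and define a radial function on $\rn$ by $\eta(y)=(\DD^kU)(|y|^{1/\gamma})$. By \eqref{p:rad}, we have $|\tf^ku|=z_kr^k|\DD^kU|$ and $|\tf^mu|=z_mr^k|(\DD^kU)'|$. Since
\[
n\gamma=n+kp^*=n+kp+(\gamma-1)p,
\]
the substitution $|y|=r^\gamma$ gives
\begin{equation}\label{q:sub}
\|\tf^ku\|_{p^*}=z_k\gamma^{-\frac1{p^*}}\|\eta\|_{p^*},\qquad\|\tf^mu\|_p=z_m\gamma^{1-\frac1p}\|\nabla\eta\|_p .
\end{equation}
Thus \eqref{i:sob} and \eqref{p:z} yield \eqref{i:main} with $C=K_{n,m,p}$.

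Conversely, $S_{n,p}$ is approached by radial functions $\eta\in C_c^\infty(\rn)$ that are constant near the origin. Each of them comes from a radial $u\in C_c^\infty(\rn)$. Indeed, take for $U$ a suitable multiple of $\int_r^\infty(s^2-r^2)^{k-1}\eta(s^\gamma e_1)\,s\dd s$, which is a polynomial in $r^2$ for small $r$.
\end{proof}

The next proposition contains the directional identity on which everything else depends.

\begin{proposition}\label{q:dir}
Let $a$ and $e$ be unit vectors, and let $u$ be $m$-times weakly differentiable. Then
\begin{align}
\partial_a\big(\Pi_a\tf^ku\big)&=\Pi_a\big(a\con\tf^mu\big),\label{q:dir1}\\
\Pi_a\big(a\con Z_m(e)\big)&=d_m^{-1/2}\,(a\cdot e)\,\Pi_aZ_k(e).\label{q:dir2}
\end{align}
\end{proposition}

\begin{proof}
Let $B\in\HH_k$ satisfy $a\con B=0$. The corresponding harmonic polynomial $b$ satisfies $\partial_ab=0$, so $(a\cdot x)b(x)$ is harmonic. In other words, the symmetrization of $a\otimes B$ is already trace-free. Hence $\langle B,a\con W^\circ\rangle=\langle B,a\con W\rangle$ for every symmetric tensor $W$ of order $m$. It remains to take $W=\nabla^mu$ and $W=e^{\otimes m}$, and to use \eqref{p:z}.
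\end{proof}

We now construct the matrix field. Define a function on $\HH_k$ by
\[
G(B)=|B|^\theta-\eps|B|^{\theta-4}Q(B),\qquad G(0)=0 .
\]
Here $\eps=0$ if $m=2$, and $\eps=\eps_0/m$ if $m\ge3$, where $\eps_0\in(0,\frac14)$ is an absolute constant chosen below. The function $G$ is $O(n)$-invariant, even, homogeneous of degree $\theta\ge1$ and locally Lipschitz. Away from the origin it is smooth and positive. We put $\nabla G(0)=0$. For $A\in\HH_k$ and $y\in\rn$ we set
\begin{align*}
M(A)&=n\,\E\big[G(\Pi_aA)\,a\otimes a\big],\\
F(A,y)&=\frac n\theta\,\E\big[(a\cdot y)\,\big(a\otimes\Pi_a\nabla G(\Pi_aA)\big)^\circ\big]\in\HH_m .
\end{align*}
The matrix $M(A)$ is positive semidefinite. By \eqref{q:dir1} and the chain rule,
\begin{equation}\label{q:div}
y\cdot\Div M(\tf^ku)=n\,\E\big[(a\cdot y)\,\partial_aG(\Pi_a\tf^ku)\big]=\theta\,\big\langle F(\tf^ku,y),\tf^mu\big\rangle .
\end{equation}

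\begin{proposition}\label{q:zon}
Assume that $(n,m,p)$ is admissible. There is $\mu>0$ such that, for every unit vector $e$,
\[
M(Z_k(e))=\mu\,(e\otimes e+\gamma P_e),\qquad F(Z_k(e),e)=\mu\,d_m^{-1/2}Z_m(e).
\]
\end{proposition}

\begin{proof}
Write $Z=Z_k(e)$ and $s=a\cdot e$. The tensor $z_k\Pi_aZ$ is the trace-free part of $(P_ae)^{\otimes k}$ in the hyperplane $a^\perp$. Hence $\Pi_aZ$ equals $(1-s^2)^{k/2}$ times an orthogonal image of one fixed nonzero tensor. Therefore
\begin{equation}\label{q:sin}
|\Pi_aZ|^2=c_1(1-s^2)^k,\qquad G(\Pi_aZ)=c_2(1-s^2)^{k\theta/2}
\end{equation}
with $c_1,c_2>0$. The matrix $M(Z)$ is $O_e$-invariant. Its eigenvalue in the direction $e$ is $\mu=n\E[s^2G(\Pi_aZ)]$, and its eigenvalue on $e^\perp$ is $\frac n{n-1}\E[(1-s^2)G(\Pi_aZ)]$. Since $s^2$ has the beta distribution with parameters $\frac12$ and $\frac{n-1}2$, the second eigenvalue is $\frac{n-1+k\theta}{n-1}\mu=\gamma\mu$.

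The tensor $F(Z,e)$ is $O_e$-invariant, so it is a multiple of $Z_m(e)$. By \eqref{q:dir2} and Euler's identity,
\[
\langle F(Z,e),Z_m(e)\rangle=\frac n\theta\,d_m^{-1/2}\,\E\big[s^2\langle\nabla G(\Pi_aZ),\Pi_aZ\rangle\big]=\mu\,d_m^{-1/2}.\qedhere
\]
\end{proof}

The quartic term in $G$ is there to make $\det M$ smallest at zonal tensors. It does so because of the following estimate.

\begin{proposition}\label{q:quart}
Assume that $k\ge2$ and $n\ge100k^2$. Let $A\in\HH_k$, $|A|=1$, and let $e$ be a unit eigenvector for the largest eigenvalue of $\Sigma(A)$. Then
\[
Q(Z_k(e))-Q(A)\ge\frac{1-\langle A,Z_k(e)\rangle^2}{4k}.
\]
\end{proposition}

\begin{proof}
Write $Z=Z_k(e)$ and $A=\cos t\,Z+\sin t\,A'$, where $A'\perp Z$ and $|A'|=1$. Put $d=d_k$ and $\rho=1-d$, so that $0\le\rho\le k/n$. Denote the largest eigenvalue $|e\con A|^2$ of $\Sigma(A)$ by $d-\delta$. Since $Z$ is an eigenvector of $\Lambda_e$, \eqref{p:gap} gives
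\[
\delta=\sin^2t\,\big(d-|e\con A'|^2\big)\ge\frac{\sin^2t}{2k}.
\]
It therefore suffices to prove that $Q(Z)-Q(A)\ge\delta/2$. We have $\Sigma(Z)=d\,e\otimes e+\frac\rho{n-1}P_e$, and so $Q(Z)=d^2+\frac{\rho^2}{n-1}$.

If $\delta\ge\frac1{10}$, the claim follows from $Q(A)\le d-\delta$ and $Q(Z)\ge d-\rho$.

Let $\delta<\frac1{10}$. The restriction of $\Sigma(A)$ to $e^\perp$ has trace $\rho+\delta$. It equals $(L_0+L_1)^*(L_0+L_1)$, where $L_0b=\cos t\,b\con Z$ and $L_1b=\sin t\,b\con A'$ for $b\in e^\perp$. The matrix $L_0^*L_0$ is a multiple of the identity, and the operator norm of $L_0$ satisfies $\|L_0\|^2\le\frac1{n-1}$. The Hilbert--Schmidt norm of $L_1$ satisfies
\[
|L_1|^2=\sin^2t\,\big(1-|e\con A'|^2\big)=\rho\sin^2t+\delta\le2\delta .
\]
Hence the trace-free part of this restriction has squared norm at most
\[
\big(|L_1|^2+2\|L_0\||L_1|\big)^2\le8\delta^2+\frac{16\delta}{n-1}.
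\]
As $e$ is an eigenvector of $\Sigma(A)$, we obtain
\[
Q(A)\le(d-\delta)^2+\frac{(\rho+\delta)^2}{n-1}+8\delta^2+\frac{16\delta}{n-1}\le Q(Z)-\delta\Big(2d-9\delta-\frac{19}{n-1}\Big).
\]
The last bracket exceeds $\frac12$.
\end{proof}

We come to the main estimate.

\begin{proposition}\label{q:key}
The absolute constants $\eps_0$ and $C_0$ can be chosen so that the following holds for every admissible triple. If $A\in\HH_k$, $|A|=1$, and $e$ is a unit vector, then
\begin{align}
(\det M(A))^{1/n}&\ge\mu\,\gamma^{\frac{n-1}n},\label{q:det}\\
|F(A,e)|&\le\mu\,d_m^{-1/2}.\label{q:F}
\end{align}
Equality holds in \eqref{q:F} only if $A=\pm Z_k(e)$.
\end{proposition}

\begin{proof}
Assume first that $m=2$. Every unit vector $\nu\in\HH_1=\rn$ equals $Z_1(\nu)$. By Proposition~\ref{q:zon}, equality holds in \eqref{q:det}, and
\[
M(A)=\mu\Big(\gamma|A|^\theta I-\frac\theta{n-1}|A|^{\theta-2}A\otimes A\Big)\quad\text{for all $A\ne0$.}
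\]
Let $u$ be smooth, and consider a point where $\nabla u=\nu$ and $\nabla^2u=H$. Differentiation gives
\begin{align*}
\frac{\Div M(\nabla u)}{\mu\theta}&=\gamma H\nu-\frac{H\nu+(\tr H)\nu+(\theta-2)(\nu\cdot H\nu)\nu}{n-1}\\
&=\frac n{n-1}(\nu\cdot H^\circ\nu)\,\nu+\Big(\gamma-\frac1{n-1}\Big)P_\nu H^\circ\nu .
\end{align*}
Comparing this with \eqref{q:div}, we find that
\[
\frac{F(\nu,e)}\mu=\frac n{n-1}(e\cdot\nu)(\nu\otimes\nu)^\circ+\Big(\gamma-\frac1{n-1}\Big)(\nu\otimes P_\nu e)^\circ ,
\]
and so
\[
\frac{|F(\nu,e)|^2}{\mu^2}=\frac n{n-1}(e\cdot\nu)^2+\frac12\Big(\gamma-\frac1{n-1}\Big)^2\big(1-(e\cdot\nu)^2\big).
\]
Here $\gamma=\frac n{n-p}$. The condition $p<p_n$ says precisely that $\frac12(\gamma-\frac1{n-1})^2<\frac n{n-1}=d_2^{-1}$. This settles the case $m=2$.

Now assume \eqref{m:B} with $C_0\ge100$. Then $1\le\theta\le2p$. Below, $C$ denotes absolute constants that do not depend on $\eps_0$ or $C_0$.

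\emph{Step 1: approximation of $M$ and $F$.} Fix a unit vector $e$, write $Z=Z_k(e)$, and fix a unit tensor $A'\perp Z$ in $\HH_k$. Put
\[
A_t=\cos t\,Z+\sin t\,A',\qquad 0\le t\le\tfrac\pi2 .
\]
Up to sign, every unit tensor has this form. Since $M$ is even and $F$ is odd in $A$, the sign plays no role. For a function $\varphi$ on $[0,\frac\pi2]$ with values in a normed space and differentiable at $0$, we write
\[
[\varphi]=|\varphi(0)|+|\varphi'(0)|+\sup_{t>0}t^{-2}|\varphi(t)-\varphi(0)-t\varphi'(0)| .
\]
Clearly $[\varphi]\le C\|\varphi\|_{C^2}$. For a unit vector $a\ne\pm e$, set
\begin{gather*}
\xi=|Z-\Pi_aZ|^2+|A'-\Pi_aA'|^2,\qquad b=|\Pi_aZ|\in(0,1],\qquad\zeta=\theta\xi+\theta^2\xi^2b^{-2},\\
\varphi_0(t)=G(\Pi_aA_t)-1+\eps Q(A_t),\qquad\varphi_1(t)=\theta^{-1}\Pi_a\nabla G(\Pi_aA_t)-A_t .
\end{gather*}
We claim that
\begin{equation}\label{q:phi}
[\varphi_0]\le C\big(\zeta+\eps\sqrt\xi\big),\qquad[\varphi_1]\le C\big(\zeta+\sqrt\xi+\eps\big).
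\end{equation}

Suppose that $\xi\le\frac14$. Write $B_t=\Pi_aA_t$ and $q(t)=|B_t|^2=1-|A_t-B_t|^2$. Then
\[
\tfrac34\le q\le1,\qquad\|B_t-A_t\|_{C^2}\le C\sqrt\xi,\qquad\|q-1\|_{C^2}\le C\xi .
\]
Consequently $\|q^s-1\|_{C^2}\le C\zeta$ for $-3\le s\le\theta$. Now \eqref{q:phi} follows from the bounds on the derivatives of $Q$ and the formulas
\begin{align*}
G(B_t)&=q^{\frac\theta2}-\eps q^{\frac\theta2-2}Q(B_t),\\
\theta^{-1}\nabla G(B_t)&=q^{\frac\theta2-1}B_t-\eps\Big(\tfrac{\theta-4}\theta\,q^{\frac\theta2-3}Q(B_t)B_t+\tfrac1\theta\,q^{\frac\theta2-2}\nabla Q(B_t)\Big).
\end{align*}

Suppose that $\xi>\frac14$. For $0<|B|\le1$ and $j=1,2,3$ we have $|D^jG(B)|\le C\theta^j|B|^{1-j}$, because $\theta\ge1$. If $t\le b/2$, then $|\Pi_aA_t|\ge b/2$, and hence $|\varphi_i''(t)|\le C\theta^2b^{-2}$ for $i=0,1$. If $t>b/2$, we use $|\varphi_i|\le C$ and $|\varphi_i'(0)|\le C\theta/b$ instead. Altogether $[\varphi_i]\le C\theta^2b^{-2}\le C\zeta$, and \eqref{q:phi} is proved.

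Next we average over $a$. By \eqref{p:Pi} and \eqref{p:mom}, $(\E\xi^8)^{1/8}\le Ck/n$. In \eqref{q:sin} we have $c_1\ge\E b^2\ge\frac12$, and
\[
\E(1-a_1^2)^{-4k}=\prod_{i=1}^{4k}\frac{n-2i}{n-1-2i}\le2 .
\]
So $\E b^{-8}\le C$. H\"older's inequality and \eqref{m:B} now give
\[
(\E\zeta^2)^{1/2}\le\frac{C\theta k}n\le\frac C{C_0m^2},\qquad(\E\xi)^{1/2}\le\frac C{\sqrt{C_0}\,m}.
\]
Since $n\E[a\otimes a]=I$, we can write
\begin{equation}\label{q:exp}
M(A_t)=\big(1-\eps Q(A_t)\big)I+R_0(t),\qquad F(A_t,e)=(e\otimes A_t)^\circ+R_1(t),
\end{equation}
where $R_0=n\E[\varphi_0\,a\otimes a]$ and $R_1=n\E[(a\cdot e)(a\otimes\varphi_1)^\circ]$. We measure $R_0$ in the operator norm. For a unit vector $y$ and a unit tensor $W\in\HH_m$, \eqref{p:mom} shows that the functions $n(a\cdot y)^2$ and $n|a\cdot e||a\con W|$ have mean square at most $C$. Testing $R_0$ against $y\otimes y$ and $R_1$ against $W$, we deduce from \eqref{q:phi} and the Cauchy--Schwarz inequality that
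\begin{equation}\label{q:R}
[R_0]\le\delta_0:=\frac C{\sqrt{C_0}\,m^2},\qquad[R_1]\le\delta_1:=\frac Cm\Big(\eps_0+\frac1{\sqrt{C_0}}\Big).
\end{equation}
The derivatives $R_0'(0)$ and $R_1'(0)$ are obtained by differentiating under the average. In particular, they depend on $A'$ linearly and $O_e$-equivariantly.

\emph{Step 2: proof of \eqref{q:F}.} We may assume that $\delta_1\le1$. Write $F(A_t,e)=\beta(t)Z_m(e)+F^\perp(t)$ with $F^\perp(t)\perp Z_m(e)$. By Proposition~\ref{q:zon}, $\beta(0)=\mu d_m^{-1/2}$ and $F^\perp(0)=0$. By \eqref{p:z} and \eqref{q:exp},
\[
\beta(t)=\sqrt{d_m}\cos t+\langle R_1(t),Z_m(e)\rangle ,
\]
and $\langle R_1'(0),Z_m(e)\rangle=0$ by \eqref{p:inv}. Together with \eqref{q:R} and \eqref{p:gap}, this yields
\[
|\beta(0)-\sqrt{d_m}|\le\delta_1,\qquad|\beta(t)-\beta(0)\cos t|\le2\delta_1t^2,\qquad|F^\perp(t)|\le\sqrt{d_m-\tfrac1{2m}}\,\sin t+3\delta_1t .
\]
Hence
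\[
|F(A_t,e)|^2\le\beta(0)^2-\Big(\frac1{2m}-C\delta_1\Big)\sin^2t .
\]
We now fix $\eps_0$ so small that the bracket is positive for all sufficiently large $C_0$. This gives \eqref{q:F} together with its case of equality.

\emph{Step 3: proof of \eqref{q:det}.} Given $A$, choose $e$ as in Proposition~\ref{q:quart} and write $A=\pm A_t$. Since $\sin t\ge2t/\pi$, that proposition gives
\[
\eps\big(Q(Z)-Q(A_t)\big)\ge\frac{\eps_0t^2}{10m^2}.
\]
We fix $C_0$ so large that, in addition, $\delta_0\le\eps_0/(20m^2)$. Put $M_0=M(Z)$. Then $\frac12I\le M_0\le I$, by \eqref{q:exp} and because $G\le1$ on the unit ball. By \eqref{q:exp} and \eqref{q:R},
\[
M(A_t)\ge M_0+2\delta_0t^2I+tR_0'(0)-\delta_0t^2I\ge(1+\delta_0t^2)M_0+tR_0'(0).
\]
Let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $M_0^{-1/2}R_0'(0)M_0^{-1/2}$. They satisfy $|\lambda_i|\le2\delta_0$. Their sum is an $O_e$-invariant linear functional of $A'$, so it vanishes by \eqref{p:inv}. Using $\log(1+x)\ge x-x^2$ for $|x|\le\frac12$, we arrive at
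\[
\frac1n\log\frac{\det M(A_t)}{\det M_0}\ge\frac1n\sum_{i=1}^n\log(1+\delta_0t^2+t\lambda_i)\ge\delta_0t^2\,(1-\delta_0t^2-4\delta_0)\ge0 .
\]
Since $\det M_0=\mu^n\gamma^{n-1}$ by Proposition~\ref{q:zon}, this is \eqref{q:det}.
\end{proof}

We can now prove the three theorems.

\begin{proof}[Proof of Theorem~\ref{t:const}]
In view of Proposition~\ref{q:rad}, only \eqref{m:ineq} remains to be proved. Put $v=\tf^ku$ and $w=\tf^mu$. We may assume that $\|v\|_{p^*}=1$. Let $\phi$ and $\Omega$ be given by the Brenier--McCann theorem for $f=|v|^{p^*}$ and $g=h^{p^*}$. When $p=1$, we read $|v|^{\theta-1}$ as the characteristic function of $\{v\ne0\}$.

Note that $\theta=p^*(n-1)/n$. By the arithmetic--geometric mean inequality, \eqref{q:det} and \eqref{p:MA},
\begin{equation}\label{r:amgm}
\tr\big(M(v)D^2\phi\big)\ge n\big(\det M(v)\det D^2\phi\big)^{\frac1n}\ge n\mu\gamma^{\frac{n-1}n}f\,g(\nabla\phi)^{-\frac1n}
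\end{equation}
a.e.\ on $\{v\ne0\}$. Integration gives
\begin{equation}\label{r:low}
\int_\Omega\tr\big(M(v)D^2\phi\big)\dd x\ge n\mu\gamma^{\frac{n-1}n}\int_{\rn}h^\theta\dd y .
\end{equation}

Let $J=(\int|y|^{p'}g\dd y)^{1/p'}$ if $p>1$, and $J=1$ if $p=1$. We have
\begin{equation}\label{r:hol}
\int_\Omega|v|^{\theta-1}|\nabla\phi||w|\dd x\le J\|w\|_p<\infty .
\end{equation}
For $p>1$ this is H\"older's inequality, since $(\theta-1)p'=p^*$. For $p=1$ it holds because $|\nabla\phi|\le1$ a.e.\ on $\{v\ne0\}$.

We integrate by parts along lines. Fix a unit vector $a$ and put $G_a=G(\Pi_av)$. By \eqref{q:dir1}, $|\partial_aG_a|$ is bounded by a multiple of $|v|^{\theta-1}|w|$, uniformly in $a$. Hence $\partial_aG_a\in L^1(\rn)$ and $\partial_aG_a\,\partial_a\phi\in L^1(\Omega)$. Also $G_a\in L^{n/(n-1)}(\rn)$, and $G_a=0$ a.e.\ outside $\Omega$.

Therefore, on almost every line $\ell$ parallel to $a$, the function $G_a$ is absolutely continuous and tends to zero at both ends of the interval $\ell\cap\Omega$. On this interval $\psi=\partial_a\phi$ is nondecreasing. For $\tau>0$, the function $(G_a-\tau)_+$ has compact support in the interval, so
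\[
\int(G_a-\tau)_+\dd\psi=-\int_{\{G_a>\tau\}}\partial_aG_a\,\psi .
\]
The absolutely continuous part of the measure $\mathrm d\psi$ has density $a\cdot D^2\phi\,a$. Letting $\tau\to0$, we get
\begin{equation}\label{r:line}
\int_{\ell\cap\Omega}G_a\;a\cdot D^2\phi\,a\le\int_{\ell\cap\Omega}G_a\dd\psi=-\int_{\ell\cap\Omega}\partial_aG_a\,\partial_a\phi .
\end{equation}
We integrate this over $\ell$ and average over $a$. By \eqref{q:div} and \eqref{q:F},
\begin{equation}\label{r:up}
\int_\Omega\tr\big(M(v)D^2\phi\big)\dd x\le-\theta\int_\Omega\langle F(v,\nabla\phi),w\rangle\dd x\le\frac{\theta\mu}{\sqrt{d_m}}\int_\Omega|v|^{\theta-1}|\nabla\phi||w|\dd x .
\end{equation}

Finally,
\begin{equation}\label{r:h}
n\int_{\rn}h^\theta\dd y=\frac{\theta J}{S_{n,p}} .
\end{equation}
This is immediate for $p=1$. For $p>1$, the function $|\nabla h|^p$ is proportional to $|y|^{p'}h^{p^*}$, and so $n\int h^\theta=-\theta\int h^{\theta-1}y\cdot\nabla h=\theta J\|\nabla h\|_p$. Combining \eqref{r:low}, \eqref{r:up}, \eqref{r:hol} and \eqref{r:h}, we conclude that $1\le K_{n,m,p}\|w\|_p$.
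\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:extr}]
Put $\beta=\gamma\frac{n-p}{p-1}$. Admissibility implies that $n-p>k(p-2)$, that is, $\beta>2k$. Hence the integral defining $U_0$ converges, and $\DD^kU_0$ is a nonzero multiple of $(1+r^{\gamma p'})^{1-n/p}$. Let $u_0(x)=U_0(|x|)$. For $0\le j\le m$, the tensor $\nabla^ju_0$ is bounded near the origin and is $O(|x|^{2k-j-\beta})$ at infinity. Since $p(\beta-k+1)=p'(n+k-1)>n$, we have $u_0\in V_0^mL^p(\rn)$. By \eqref{q:sub} and \eqref{p:h}, $u_0$ gives equality in \eqref{m:ineq}. So do its multiples, dilates and translates.

Conversely, assume that $u$ gives equality. We keep the notation of the preceding proof, and we first suppose that $\|v\|_{p^*}=1$. Then equality holds in \eqref{r:amgm}, \eqref{r:hol} and \eqref{r:up}. It also holds in \eqref{r:line} for almost every $a$ and $\ell$.

We have $\nabla\phi\ne0$ a.e.\ on $\{v\ne0\}$, and there we put $e=\nabla\phi/|\nabla\phi|$. Equality in \eqref{r:hol} means that $|w|^p=c|v|^{p^*}|\nabla\phi|^{p'}$ a.e.\ in $\Omega$, for some $c>0$. The cases of equality in \eqref{q:F} and in the arithmetic--geometric mean inequality then show that, a.e.\ on $\{v\ne0\}$,
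\begin{equation}\label{e:str}
v=\pm|v|Z_k(e),\qquad w=\mp|w|Z_m(e),\qquad D^2\phi=\lambda\,(\gamma\,e\otimes e+P_e),
\end{equation}
where $\lambda=\lambda(x)>0$.

We claim that $v\ne0$ a.e.\ in $\Omega$. By \eqref{q:dir1}, \eqref{q:dir2} and \eqref{e:str},
\[
|\partial_a(\Pi_av)|\le c'\,|v|^{p^*/n}|\nabla\phi|^{p'-1}\,|\Pi_av|\quad\text{a.e.\ in $\Omega$,}
\]
with a constant $c'$. The factor in front of $|\Pi_av|$ is locally integrable in $\Omega$. By Gronwall's lemma, for almost every line $\ell$ parallel to $a$, the function $\Pi_av$ vanishes either identically or nowhere on $\ell\cap\Omega$. For almost every $a$, the sets $\{\Pi_av\ne0\}$ and $\{v\ne0\}$ agree up to a null set, by \eqref{e:str} and \eqref{q:sin}. Hence the characteristic function of $\{v\ne0\}$ has vanishing distributional gradient in $\Omega$. As $\Omega$ is connected, the claim follows.

Thus $G_a>0$ on $\ell\cap\Omega$ for almost every $a$ and $\ell$. Equality in \eqref{r:line} now forces $\mathrm d\psi$ to be absolutely continuous. So the distribution $\partial_a^2\phi$ belongs to $L^1_{\rm loc}(\Omega)$ for almost every $a$, and therefore $\nabla\phi\in W^{1,1}_{\rm loc}(\Omega)$.

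Set $\Psi=|\nabla\phi|^{1/\gamma-1}\nabla\phi$ and $\kappa=\lambda|\nabla\phi|^{1/\gamma-1}$. Let $E\subset\Omega$ be compact, with $|\nabla\phi|\le R$ on $E$. Since $\det D^2\phi=\gamma\lambda^n$, it follows from \eqref{p:MA} that
\[
\gamma\int_E\kappa^n\dd x\le\int_{|y|\le R}|y|^{\frac n\gamma-n}\dd y<\infty .
\]
The maps $(|\nabla\phi|^2+\tau)^{(1/\gamma-1)/2}\nabla\phi$ converge to $\Psi$ as $\tau\to0^+$, and their gradients are bounded by a multiple of $\kappa$. Hence $\Psi\in W^{1,1}_{\rm loc}(\Omega)$, and \eqref{e:str} gives $\nabla\Psi=\kappa I$. For $i\ne j$ we have $\partial_j\kappa=\partial_i\partial_j\Psi_i=0$ in the sense of distributions, so $\kappa$ is a positive constant. After a translation and a dilation of $u$ we may assume that $\Psi(x)=x$, that is,
\[
\nabla\phi(x)=|x|^{\gamma-1}x\quad\text{in $\Omega$.}
\]
This map pushes $f$ forward to the everywhere positive density $g$, so the convex set $\Omega$ is the whole space. Since $n(\gamma-1)=kp^*$, equations \eqref{p:MA} and \eqref{e:str} yield
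\[
v(x)=\pm c\,(1+|x|^{\gamma p'})^{1-\frac np}\,(x^{\otimes k})^\circ
\]
for some $c>0$. The sign does not depend on $x$, because $v$ is weakly differentiable and $\rn\setminus\{0\}$ is connected. By \eqref{p:rad}, $\tf^k(u-c''u_0)=0$ for a constant $c''$. This is also true, with $c''=0$, in the case $v=0$ that we set aside.

Let $\tilde u=u-c''u_0$. Taking the divergence of $\tf^k\tilde u=0$ a total of $k$ times gives $\Delta^k\tilde u=0$. Thus $\nabla^k\tilde u$ is polyharmonic and belongs to $L^{p^*}$, so it vanishes. Hence $\tilde u$ is a polynomial, and the decay condition forces $\tilde u=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:break}]
The statement about radial functions is contained in Proposition~\ref{q:rad}. Put $\sigma=\frac1\alpha-1\in(0,1+\sqrt2)$, so that $n/p^*=\sigma$ and $n/p=\sigma+1$. By \eqref{p:S} and \eqref{i:K},
\begin{equation}\label{b:K}
\lim_{n\to\infty}\omega_n^{1/n}K_{n,2,p}=\frac1{\sigma+1}.
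\end{equation}

Let $\chi\in C_c^\infty(\R)$ satisfy $0\le\chi\le\chi(0)=1$, and let $L>1$. With $r=|x|$ and $t=x_1/r$, consider
\[
u(x)=x_1\varphi(r),\qquad\varphi(r)=r^{-\sigma}\chi\big(L^{-1}\log r\big).
\]
Up to a multiple of the identity, $\nabla^2u$ equals
\[
\frac{\varphi'}r(e_1\otimes x+x\otimes e_1)+t\,(r\varphi''-\varphi')\frac{x\otimes x}{r^2}.
\]
Therefore $|\tf^2u|\le\Phi$, where
\[
\Phi^2=2(1-t^2)\varphi'^2+t^2(\varphi'+r\varphi'')^2\le\sigma^2r^{-2\sigma-2}\big(2(1-t^2)+\sigma^2t^2+O(L^{-1})\big).
\]
Put $\varrho=r\sqrt{1-t^2}$. Since $\sigma^2/2-1\le\sigma+1$, we have $(2(1-t^2)+\sigma^2t^2)(1-t^2)^{\sigma+1}\le2$, and thus
\[
\max\varrho^{\sigma+1}\Phi\le\sqrt2\,\sigma+O(L^{-1}).
\]
On the other hand, $\varrho^\sigma|\nabla u|=1$ at $x_1=0$, $\varrho=1$.

Both $|\nabla u|$ and $\Phi$ are continuous compactly supported functions of $(x_1,\varrho)$ that do not depend on $n$. For any such function $\Theta\ge0$ and any fixed $\beta>0$, with $s=n/\beta$,
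\[
\big((n-1)\omega_{n-1}\big)^{-\frac1s}\|\Theta\|_s=\Big(\iint\Theta^s\varrho^{n-2}\dd\varrho\dd x_1\Big)^{\frac1s}\to\max\varrho^\beta\Theta\quad\text{as $n\to\infty$.}
\]
Since $((n-1)\omega_{n-1}/\omega_n)^{1/n}\to1$, it follows that
\[
\liminf_{n\to\infty}\ \omega_n^{1/n}\frac{\|\nabla u\|_{p^*}}{\|\tf^2u\|_p}\ge\frac1{\sqrt2\,\sigma+O(L^{-1})}.
\]
As $\sqrt2\,\sigma<\sigma+1$, this exceeds the limit in \eqref{b:K} once $L$ is large enough.
\end{proof}

\section{Examples of sharp Sobolev inequalities}\label{s:ex}
We close with three particular cases of Theorems~\ref{t:const} and~\ref{t:extr}.

The first is the isoperimetric inequality of order $m$. If $m=2$ and $n\ge2$, or if $m\ge3$ and $n\ge C_0m^3$, then
\[
n\omega_n^{\frac1n}\left(\frac{n+m-3}{n+2m-4}\right)^{\frac12}\left(\frac{n+m-2}{n-1}\right)^{\frac{n-1}n}\|\tf^{m-1}u\|_{\frac n{n-1}}\le\int_{\rn}|\tf^mu|\dd x ,
\]
and the constant is sharp. The role of the characteristic function of a ball is taken by $u(x)=(1-|x|^2)_+^{m-1}$. For this function, $\tf^mu$ is a measure carried by the unit sphere. By \eqref{q:sub}, equality holds if the right-hand side is read as the total variation of that measure.

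The second concerns the Hessian. For $n\ge2$ and $1<p<p_n$,
\[
\|\nabla u\|_{p^*}\le S_{n,p}\sqrt{\frac n{n-1}}\,\Big(1-\frac pn\Big)^{\frac{n-1}n}\,\Big\|\nabla^2u-\frac{\Delta u}nI\Big\|_p .
\]
Up to multiples, dilations and translations, equality holds exactly when
\[
\nabla u(x)=\big(1+|x|^{\frac{p^*}{p-1}}\big)^{1-\frac np}\,x .
\]

In the third, the full gradient appears on the right-hand side. Plancherel's theorem gives $\|\tf^mu\|_2=z_m\|\nabla^mu\|_2$. Hence, for $m\ge3$ and $n\ge2C_0m^3$,
\[
\|\tf^{m-1}u\|_{\frac{2n}{n-2}}\le S_{n,2}\Bigg(\prod_{j=2}^{m-1}\frac{n+j-3}{n+2j-4}\Bigg)^{\frac12}\left(\frac{n-2}{n+2m-4}\right)^{\frac{n-1}n}\|\nabla^mu\|_2 ,
\]
with equality exactly for the functions of Theorem~\ref{t:extr}.

\end{document}
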